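\documentclass[oneside,english]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HH}{\mathit{HH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Link homology theories and ribbon concordances in homotopy cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every multiplicative link TQFT sends strongly homotopy-ribbon concordances in $S^3\times I$ to split injections. For Khovanov homology we go further: a strongly homotopy-ribbon concordance in any homotopy $S^3\times I$ makes the Khovanov homology of one end a direct summand of that of the other. The same method shows that the Rasmussen invariant vanishes on knots which are slice in a punctured homotopy $4$-sphere without $1$-handles or without $3$-handles. In particular, it vanishes on every knot which shares its $0$-surgery with a ribbon knot.
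\end{abstract}

\maketitle

\section{Introduction}

Let $L_0$ and $L_1$ be oriented links in $S^3$, and let $W$ be a \emph{homotopy cylinder}, meaning a smooth oriented $h$-cobordism from $S^3$ to $S^3$. A concordance from $L_0$ to $L_1$ in $W$ is a disjoint union $C$ of smooth oriented annuli, each running from a component of $L_0$ in the incoming boundary to a component of $L_1$ in the outgoing boundary. Turning it upside down gives a concordance $\bar C\subset\bar W$. When $W=S^3\times I$ and $C$ has no local maxima, $C$ is called \emph{ribbon}. Gordon \cite{Gor} observed that the exterior of a ribbon concordance is built from the exterior of $L_0$ using only $1$- and $2$-handles. A concordance in any homotopy cylinder whose exterior has this property is called \emph{strongly homotopy-ribbon}.

Zemke \cite{Zem} showed that ribbon concordances induce injections on knot Floer homology, and Levine and Zemke \cite{LZ} did the same for Khovanov homology; see \cite{CGL} for $\mathfrak{sl}(n)$ homology. Kang \cite{Kang} found a formal reason. If a vector space valued TQFT $F$ of links in $S^3$ is multiplicative, and is also either ``associative'' or ``Khovanov-like'', then $F(\bar C)F(C)=\id$ for every ribbon concordance $C$. In Floer theory the hypothesis on $C$ was soon weakened. Miller and Zemke \cite{MZ} treated strongly homotopy-ribbon concordances in all homotopy cylinders, and \cite{DLVW,Guth} allow general ribbon homology cobordisms. For Khovanov homology, the strongest result we know of is that of Gujral and Levine \cite[Theorem 1.4]{GL}, which covers strongly homotopy-ribbon concordances in the standard $S^3\times I$.

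However, the proof of Gujral and Levine uses a deformation of Khovanov homology which a general TQFT does not have. It also needs $W$ to be standard, since otherwise $C$ has no movie from which to define a map. Agol and Ren \cite[Section 1.2]{AR} draw attention to this second restriction, and suggest that one might find an exotic homotopy cylinder by showing that Khovanov homology fails to be monotone in it. (Exotic homotopy $4$-spheres have since been announced; we know of them through \cite{AP}, and use none of those results.)

In this paper we address both restrictions. Our first theorem drops the two auxiliary hypotheses from Kang's theorem, allows any target category, and enlarges the class of concordances.

\begin{thm}\label{A}
Let $C\subset S^3\times I$ be a strongly homotopy-ribbon concordance of links, and let $F$ be any multiplicative TQFT of oriented links in $S^3$. Then $F(\bar C)\circ F(C)=\id$.
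\end{thm}

Our main theorem drops the assumption that the cylinder is standard. Write $\CC(L)$ for the Bar-Natan deformation of the Khovanov complex, a bigraded complex over $\Z[H]$.

\begin{thm}\label{B}
Suppose that there is a strongly homotopy-ribbon concordance from $L_0$ to $L_1$ in some homotopy cylinder. Then there are bigrading-preserving $\Z[H]$-linear chain maps
\[
f:\CC(L_0)\to\CC(L_1),\qquad g:\CC(L_1)\to\CC(L_0)
\]
such that $g\circ f$ is homotopic to the identity.
\end{thm}

These theorems have the following consequences. The second one shows that the strategy suggested in \cite{AR} cannot succeed.

\begin{cor}\label{CorA}
Strongly homotopy-ribbon concordances in $S^3\times I$ induce split injections on Khovanov--Rozansky $\mathfrak{gl}(n)$ homology over a field, for all $n\ge2$, and on every conic strong Khovanov--Floer theory.
\end{cor}

\begin{cor}\label{CorB}
Under the hypothesis of Theorem \ref{B}, $\mathbf{Kh}^{i,j}(L_0)$ is a direct summand of $\mathbf{Kh}^{i,j}(L_1)$, for all $i,j$ and with any coefficient ring.
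\end{cor}

As a topological application, we consider the proposal of Freedman, Gompf, Morrison and Walker \cite{FGMW} to detect exotic homotopy spheres with the Rasmussen invariant \cite{Ras}. This is known to fail for Gluck twists \cite{MMSW} and for the homotopy spheres considered by Nakamura \cite{Nak}; see also \cite[Section 6]{RW}. We show that it fails for all geometrically simply connected homotopy spheres. Write $s^{\F}$ for the Rasmussen invariant over a field $\F$.

\begin{thm}\label{C}
Let $\Sigma$ be a homotopy $4$-sphere having a handle decomposition without $1$-handles, or one without $3$-handles. If knots $K_0$ and $K_1$ are joined by a connected oriented cobordism of genus $g$ in the twice punctured $\Sigma$, then
\[
|s^{\F}(K_0)-s^{\F}(K_1)|\le 2g
\]
for every field $\F$.
\end{thm}

Manolescu and Piccirillo \cite{MP} proposed looking for a knot with nonzero Rasmussen invariant which has the same $0$-surgery as a slice knot. The slice knot in such a pair can never be ribbon.

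\begin{cor}\label{CorC}
If $K$ is a ribbon knot and $S^3_0(K')\cong S^3_0(K)$, then $s^{\F}(K')=0$ for every field $\F$.
\end{cor}

We do not know whether Theorem \ref{B} holds for other multiplicative TQFTs, and our argument says nothing about homotopy spheres which need both $1$- and $3$-handles.

Several ideas in the proofs are borrowed. Doubling the concordance is due to Zemke \cite{Zem}, and describing the double by surgery on loops and tubing to spheres follows \cite{MZ,DLVW,GL}. Trading $2$-handles for cables comes from the theory of skein lasagna modules \cite{MN,RW}, and trading $1$-handles for twists comes from \cite{Roz,Wil,MMSW}. We use the deformation of Batson and Seed \cite{BS}, cones of maps from twists to the identity as in \cite{EH}, and the Koszul construction from the theory of support varieties \cite{AB}. The main new ingredients are a multiplicative series of Hochschild classes of the arc algebras (Proposition \ref{series}), and its use in Proposition \ref{functional} to cap off the cables algebraically.

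\section{Multiplicative link TQFTs and tube moves}

\subsection{Multiplicativity}

A \emph{link TQFT} is a functor $F$ defined on the category of oriented links in $S^3$ and oriented cobordisms in $S^3\times I$, taken up to isotopy rel boundary. Its target may be any category equipped with a bifunctor $\otimes$.

\begin{defn}
A link TQFT $F$ is \emph{multiplicative} if, for any disjoint balls $B_1,B_2\subset S^3$, there are isomorphisms $F(L_1\sqcup L_2)\cong F(L_1)\otimes F(L_2)$ for links $L_i\subset B_i$, under which $F(S_1\sqcup S_2)=F(S_1)\otimes F(S_2)$ for cobordisms $S_i\subset B_i\times I$.
\end{defn}

No compatibility between different splittings is required. Our main example is the following. Let $R=\Z[H]$ and $V=R[x]/(x^2-Hx)$, with counit $\epsilon(1)=0$, $\epsilon(x)=1$, and with $x$ and $H$ in quantum degree $-2$. The complex $\CC(L)$ is the cube of resolutions of this Frobenius algebra. A cobordism $S\subset S^3\times I$ induces a chain map $\CC(S)$ of bidegree $(0,\chi(S))$, which up to sign and homotopy depends only on the isotopy class of $S$; see \cite[Section 3]{LS}, which extends \cite{BN,MWW}. Thus $\CC$ is a multiplicative link TQFT with values in the homotopy category of complexes, with morphisms taken up to sign.

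\subsection{The neck-passing relation}

Let $S$ be a properly embedded oriented surface in an oriented $4$-manifold. A \emph{cord} is an arc $a$ which meets $S$ exactly in its endpoints. Attaching a tube along $a$, compatibly with orientations, gives a surface $S_a$ whose isotopy class depends only on that of $a$. A \emph{tube move} replaces $S_a$ by $S_{a'}$, where $a'$ is obtained by pushing $a$ once through $S$. This is essentially the ribbon-move of Ogasa \cite{Oga}. Surfaces related by tube moves and isotopies rel boundary are \emph{tube-equivalent}.

In a simply connected $4$-manifold, the tube-equivalence class of $S_a$ depends only on $S$ and on the components containing the ends of $a$. Indeed, the ends can slide along $S$, and a generic homotopy of cords crosses $S$ finitely many times.

\begin{prop}\label{tube}
A multiplicative link TQFT takes the same value on tube-equivalent cobordisms.
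\end{prop}

\begin{proof}
First let $U\sqcup U'$ be the two-component unlink, and let $S_\phi$ be the trace of the motion which carries $U$ once along a meridian of $U'$. We claim that $S_\phi$ is isotopic to a product. View $S^3$ in $\mathbb{C}^2$, and put
\[
U'=\{z_1=0\},\qquad U=\{z_1=\sqrt{1-\delta^2},\ |z_2|=\delta\}.
\]
Then $S_\phi$ is the trace of $U\sqcup U'$ under the loop $\mathrm{diag}(e^{i\theta},1)$ in $U(2)$. This loop is homotopic to $\mathrm{diag}(1,e^{i\theta})$, which preserves both circles. The claim follows, so $F(S_\phi)=\id$.

The rest follows Kang's proof of his strong neck-passing relation \cite[Section 4.1]{Kang}. Suppose that $S_a$ and $S_{a'}$ differ by a tube move. After an isotopy, $S_a$ is a product $(L\sqcup U)\times[t_0,t_1]$ over a short time interval, where $U$ is a cross-section of the tube. The surface $S_{a'}$ is obtained by replacing this product with the trace $S_L$ of a motion of $U$ along a meridian of $L$. Let $S^+$ be the saddle which pinches off from $L$ a small unknot $U'$ containing the encircled arc, and let $S^-$ be the death of $U'$. Then $S^-\circ S^+$ is isotopic to a product, and $S_L$ is isotopic to $S^-\circ((L\times I)\sqcup S_\phi)\circ S^+$. By multiplicativity the middle factor induces the identity, so $F(S_L)=\id$.
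\end{proof}

\section{Proof of Theorem \ref{A}}

\subsection{Unknotting the double}

Fix a ball $B\subset S^3$ containing $L_0$. A concordance in $W$ is \emph{straight} if it is the image of $L_0\times I$ under an embedding $B\times I\to W$ which is the inclusion on $B\times\{0\}$ and takes $B\times\{1\}$ into the outgoing boundary. Up to isotopy, such an embedding is the same as a framed arc.

\begin{prop}\label{double}
Let $C$ be a strongly homotopy-ribbon concordance from $L_0$ in a homotopy cylinder $W$. Then $\bar C\circ C$ is tube-equivalent in $D=W\cup\bar W$ to the double of a straight concordance.
\end{prop}

\begin{proof}
Let $W_1$ be $S^3\times I$ together with the $1$-handles, which we attach away from $B\times\{1\}$. Then $C=L_0\times I$, and $W$ is obtained from $W_1$ by attaching $2$-handles along circles $\gamma_1,\dots,\gamma_n$ disjoint from $L_0\times\{1\}$. Let $Y$ be the double of $W_1$ along its outgoing boundary. The manifold $D$ is obtained from $Y$ by replacing a neighborhood of each $\gamma_j$ with a copy $N_j$ of $D^2\times S^2$. We call a sphere $\{q\}\times S^2\subset N_j$, with either orientation, a \emph{sphere of type $j$}.

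Shrink $B$ inside itself to a ball which misses the $\gamma_j$. The doubled traces of the initial segments of this motion form an isotopy in $Y$ from $\bar C\circ C$ to the double $S_0$ of a straight concordance. Generically it crosses the $\gamma_j$ finitely many times. Seen in the complement of the $\gamma_j$, each crossing tubes the surface to a meridian sphere of some $\gamma_j$, which is a sphere of type $j$. So $\bar C\circ C$ is isotopic in $D$ to $S_0$ with finitely many such spheres tubed to its components. As $D$ is simply connected, the tube-equivalence class of such a surface depends only on the number of spheres of each type and orientation attached to each component.

Suppose that some of the spheres attached to one component form the oriented boundary of an embedded punctured $3$-sphere $\Pi$, disjoint from $S_0$ and from the other spheres. Then they can be deleted. Indeed, we may choose the cords so that a tree of them inside $\Pi$ joins these spheres together, one more joins the result to $S_0$, and the others avoid $\Pi$. The joined sphere bounds a ball in $\Pi$, so tubing to it is an isotopy.

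We use two kinds of $\Pi$, with either orientation. The product of an arc in $D^2$ with $S^2$ cancels two oppositely oriented spheres of the same type. The doubled cocore of the $i$th $1$-handle, with the neighborhoods of the $\gamma_j$ removed, is bounded by spheres whose signed count in type $j$ is the intersection number $r_{ij}$ of $\gamma_j$ with that cocore. So for each component of $S_0$, only the class of the signed count in $\Z^n$ modulo the rows of $(r_{ij})$ matters. This matrix is invertible over $\Z$, because $H_*(W,S^3)=0$. Hence all spheres can be deleted.
\end{proof}

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{CorA}}

\begin{proof}[Proof of Theorem \ref{A}]
When $W=S^3\times I$, every framed arc between the two ends can be made vertical by an isotopy which fixes its incoming end and lets its outgoing end move. Doubling this isotopy shows that the double of a straight concordance is isotopic rel boundary to a product. Now apply Propositions \ref{double} and \ref{tube}.
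\end{proof}

\begin{proof}[Proof of Corollary \ref{CorA}]
These theories are multiplicative link TQFTs; see \cite[Sections 2.2 and 3.4]{Kang}.
\end{proof}

\section{Hochschild classes of arc algebras}

\subsection{Arc algebras}

We work with complexes in Bar-Natan's category of crossingless tangles and dotted cobordisms over $R$ \cite{BN}, and use the same letter for a diagram and for its complex. A $(2k,2l)$-tangle has $2k$ upper and $2l$ lower endpoints, oriented alternately, and $TT'$ is $T$ stacked on $T'$. Differentials raise degree. Unless we say otherwise, complexes carry the usual shifts, so that Reidemeister moves are homotopy equivalences. The quantum grading is ignored except where it is mentioned.

We recall the following from \cite{Kho}, whose constructions apply verbatim to $V$. A \emph{matching} is a crossingless $(2k,0)$-tangle without circles. The arc algebra is $A_k=\bigoplus_{a,b}\CC(\bar ab)$, with an idempotent $e_a$ for each matching $a$. It is free of finite rank over $R$. It is a symmetric algebra, whose trace $\tr$ is $\epsilon^{\otimes k}$ on each $e_aA_ke_a=V^{\otimes k}$ and zero elsewhere. A tangle $T$ gives a complex of bimodules $\bigoplus_{a,b}\CC(\bar aTb)$, projective on each side, and stacking becomes tensor product. When the endpoints are grouped into several blocks, we close each block separately and use the tensor product of their arc algebras.

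The tangle $a\bar b$ gives the projective bimodule $A_ke_a\otimes e_bA_l$, and tangle morphisms out of it are the same as bimodule morphisms. So a bounded above complex of finitely generated projective bimodules can be regarded as a complex of tangles and inserted into a diagram.

At a crossing $c$, the reverse saddle $h_c$ satisfies
\begin{equation}\label{slide}
\partial h_c+h_c\partial=x_p+x_{p'}-H,
\end{equation}
where $x_p$ and $x_{p'}$ are the dots just before and just after $c$ on either one of the two strands. Thus sliding a dot through an even number of crossings does not change its homotopy class.

\begin{lem}\label{rigid}
Let $T$ be a diagram in a disk, possibly with holes, whose strands join lower blocks of endpoints to upper blocks, in order. Let $A$ be the tensor product of the arc algebras of the upper blocks. Assume that each strand passes through crossings an even number of times, and that for every tuple $b$ of matchings, $Tb$ is isotopic to $b$ relative to the upper blocks. Then $T\cong A$ in the derived category of graded $A$-bimodules.
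\end{lem}

\begin{proof}
By the last hypothesis, the homology of $T$ lies in degree $0$ and is isomorphic to $A$ as a graded left module, compatibly with the right idempotents. So the right action is given by a graded algebra endomorphism $\varphi$ of $A$ fixing the idempotents. By \eqref{slide}, $\varphi$ fixes the dots.

Over $R$ and the dots, $e_aAe_b$ is generated by its element $1_{ab}$ of highest quantum degree. Hence $\varphi(1_{ab})=n_{ab}1_{ab}$ with $n_{ab}\in\Z$ and $n_{aa}=1$. If $b$ and $c$ differ by a saddle, then $1_{ab}1_{bc}$ is the image of $1$ under a merge or a split, so it is nonzero. Thus $n_{ab}n_{bc}=n_{ac}$. Any two matchings are joined by saddles, so this holds for all $a,b,c$. Therefore $\varphi$ is conjugation by the unit $\sum_bn_{ab}e_b$, for any fixed $a$, and $T\cong A$.
\end{proof}

\subsection{Projectors and full twists}

Let $P_k\to\id$ be a resolution of the bimodule $A_k$ by finitely generated projectives, regarded as a complex of tangles, with $P_0=\id$. This is Rozansky's projector \cite{Roz}. Let $Q_k$ be the cone of the augmentation $P_k\to\id$, and let $\Omega_k$ be the positive full twist on $2k$ strands. A complex has \emph{height} at most $h$ if it is homotopy equivalent to one which vanishes above degree $h$. Such a bound is preserved by extensions, and bounds add when tangles are glued. The following is a weak form of results of \cite{Roz,Wil}.

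\begin{lem}\label{twist}
\textup{(a)} For every crossingless $(2k,2l)$-tangle $T$, the maps $P_kT\leftarrow P_kTP_l\to TP_l$ are homotopy equivalences. Hence $Q_kT\simeq TQ_l$.

\textup{(b)} For each $k$ there is a constant $c$ such that, for all $m\ge0$, $\Omega_k^m$ has height at most $c$ and $Q_k\Omega_k^m$ has height at most $c-m$.
\end{lem}

\begin{proof}
The maps in (a) are quasi-isomorphisms of bounded above complexes of projective bimodules.

We prove (b) by induction, starting from $Q_0\simeq0$. The $0$-resolution of $\Omega_k$ is the identity tangle, in degree $-2k^2$. Projection to it has a kernel $\Omega'$ which is a bounded complex of non-identity tangles. So $\Omega_k^m$ is an iterated extension of $\id[2k^2m]$ and the complexes $\Omega'\Omega_k^{m-1-i}[2k^2i]$ for $0\le i<m$. A non-identity tangle factors as $T'T''$ through $2l<2k$ points. By isotopy and (a),
\[
T'T''\Omega_k^j\simeq T'\Omega_l^jT'',\qquad Q_kT'T''\Omega_k^j\simeq T'Q_l\Omega_l^jT''.
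\]
Both bounds now follow from the inductive hypothesis.
\end{proof}

\subsection{The belt series}

Write $A^e=A\otimes_RA^{\mathrm{op}}$. The Hochschild cohomology $\HH^*(A)=\Ext^*_{A^e}(A,A)$ is graded commutative, and we use only its even part. It acts by natural transformations on the derived category of $A\otimes A''$-modules, for any $R$-free algebra $A''$. The \emph{coefficients} of a polynomial in $(\HH^*(A)\otimes V)[w]$ are its components in $\HH^*(A)$ along $w^i$ and $xw^i$, for $i\ge1$.

Suppose that $k=k_1+\dots+k_p$, and let $e\in A_k$ be the sum of the idempotents of the matchings which close the $p$ consecutive blocks separately. Then $eA_ke=\bigotimes A_{k_j}$, and the exact functor $e(-)e$ gives a ring map $\rho:\HH^*(A_k)\to\HH^*(\bigotimes A_{k_j})$. By adjunction, multiplication by $e$ identifies the derived endomorphisms of the bimodule $A_ke$ with those of $eA_ke$. Hence
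\begin{equation}\label{rho}
\text{on }A_ke,\text{ the left action of }u\in\HH^*(A_k)\text{ is the right action of }\rho(u).
\end{equation}

\begin{prop}\label{series}
There are polynomials $\Theta_k=1+\theta_1w+\dots+\theta_kw^k$, with $\theta_i\in\HH^{2i}(A_k)\otimes V$, having the following properties.
\begin{enumerate}
\item[(a)] $\rho(\Theta_k)=\Theta_{k_1}\cdots\Theta_{k_p}$, where $\Theta_{k_j}$ lives on the $j$th tensor factor.
\item[(b)] On any $(2k-2,2k)$-tangle $\cap$ with a single cap, the left action of $\Theta_{k-1}$ equals the right action of $\Theta_k$.
\item[(c)] For $k\ge1$, the ideal generated by the coefficients of $\Theta_k$ contains a class $t:A_k\to A_k[2k]$ whose cone is isomorphic to a bounded complex of non-identity crossingless tangles.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} Let $\sigma_i$ be the positive braid generators, whose $0$-resolutions are the identity, and put $\Lambda_q=\sigma_{q-1}\cdots\sigma_1\sigma_1\cdots\sigma_{q-1}$. Closing the last strand of $\Lambda_{2k+1}$ on the right gives a diagram $E$ of $2k$ vertical strands encircled by an unknot, the \emph{belt}. Let $E'$ be obtained by changing the $2k$ crossings at which the belt passes underneath.

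In this proof, complexes are graded by the unshifted cube degree. Both $E$ and $E'$ have $2k$ negative crossings, and both become diagrams of unlinks when closed by matchings. So their homology bimodules $M$ and $M'$ are $R$-free and lie in degree $2k$. The dot at the right end of the belt gives an action of $V$, and Reidemeister II moves identify $M'$ with $A_k\otimes V$.

Give the crossings alternating signs $\eta_c$ along the belt, with $+1$ at the leftmost crossing where the belt of $E$ passes over. Let $z$ be a variable of degree $2$. Following \cite{BS}, let $E_z$ be $E[z]$ with differential $\partial+z\sum_c\eta_ch_c$, and define $E'_z$ with the same signs. The $h_c$ anticommute and square to zero, and the right sides of \eqref{slide} cancel in the alternating sum. So these are complexes.

Consider one crossing, with resolutions $T_0,T_1$ and saddle $s$. Its contribution to the differential is $s$ on $T_0$ and $\eta zs$ on $T_1$, and changing the crossing exchanges these two formulas. The map equal to $1$ on $T_0$ and $-\eta z$ on $T_1$ has degree one and anticommutes with the two differentials. Its tensor product over the changed crossings is a $V[z]$-linear chain map
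\[
\psi:E_z\to E'_z[2k],
\]
which becomes an isomorphism when $z$ is inverted.

The spectral sequence of the $z$-adic filtration degenerates by parity, so $E_z$ has homology $M[z]$, beginning in degree $2k$. By truncation, the derived category of bimodules contains a unique morphism $\iota:M[-2k]\to E_z$ inducing the identity in that degree. Moreover $\bigoplus_{i\ge0}z^i\iota$ is an isomorphism onto $E_z$. By uniqueness, $\iota$ is natural for chain maps, and in particular it commutes with $V$. Define $\iota'$ in the same way for $E'_z$. Then
\begin{equation}\label{psi}
\psi\iota=\sum_{i=0}^kz^{k-i}\iota'\psi_i
\end{equation}
for unique classes $\psi_i\in\Ext^{2i}_{A_k^e}(M,M')$. The map $\psi_0$ is an isomorphism, because $\psi$ is one after inverting $z$. The class $\theta_i=\psi_i\psi_0^{-1}$ is an endomorphism of $A_k\otimes V$ commuting with $V$, so it lies in $\HH^{2i}(A_k)\otimes V$. This defines $\Theta_k$.

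\emph{Proof of \textup{(a)}.} Place belts around the $p$ blocks side by side, and merge them by $p-1$ saddles. This gives chain maps $\mu$ and $\mu'$ from the tensor products over $R[z]$ of the deformed complexes of the blocks to $eE_ze$ and $eE'_ze$. The saddles are disjoint from the crossings, and the signs $\eta_c$ agree because the blocks have even size. So $\mu$ and $\mu'$ intertwine the maps $\psi$. Comparing the expansions \eqref{psi} and dividing by their leading terms gives
\[
\mu'_*\circ(\Theta_{k_1}\otimes\dots\otimes\Theta_{k_p})=\rho(\Theta_k)\circ\mu'_*,
\]
where $\mu'_*:eA_ke\otimes V^{\otimes p}\to eA_ke\otimes V$ is the map on homology. It is a bimodule map, and by \eqref{slide} it is linear in the dot on each belt. So it is the multiplication $V^{\otimes p}\to V$ followed by a central element of $eA_ke\otimes V$. It is surjective, since after closing up it is isotopic to the merging of split unknots. The central element is therefore a unit, and we may cancel it.

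\emph{Proof of \textup{(b)}.} In $\cap E_z$ and $\cap E'_z$, each of the two arcs of the belt meets the legs of the cap in a Reidemeister II configuration. The usual Gaussian elimination for this move cancels two identity components of $\partial$. It remains valid for the deformed differential, whose square on the local piece is a central curvature term. What survives of the local piece is the crossingless tangle $T$ consisting of the cap and the arc, tensored with $R[z]$. Its differential is zero by parity. We obtain $V[z]$-linear homotopy equivalences from $\cap E_z$ and $\cap E'_z$ to the corresponding complexes for $k-1$, stacked on $\cap$ and shifted by two.

The two factors of $\psi$ at the eliminated crossings become $zv$ for some endomorphism $v$ of $T$. Since $\psi$ is invertible after inverting $z$, so is $v$. Give $z$ the quantum degree which makes the differential homogeneous. Then $v$ is a homogeneous unit in a tensor power of $V$, so $v=\pm1$. Thus the equivalences carry $\psi$ for $k$ to $\pm z\psi$ for $k-1$. By \eqref{psi}, the two actions in (b) are conjugate by a $V$-linear bimodule automorphism of $\cap\otimes V$. They are natural, so they are equal.

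\emph{Proof of \textup{(c)}.} Let $\pi:E\to V\otimes\id$ be the projection to the $0$-resolution. At $z=0$, the map $\psi$ projects to the resolutions in which the changed crossings are resolved as the identity. The Reidemeister II equivalence for $\sigma_i^{-1}\sigma_i$ or $\sigma_i\sigma_i^{-1}$, restricted to the subcomplex where $\sigma_i^{-1}$ is resolved as the identity, is up to sign the projection to the identity resolution. Applying this for $i=1,\dots,2k$ shows that $\pi$ represents $\pm\psi_k$.

Resolve one of the two crossings $\sigma_{2k}$ of $E$. This gives a short exact sequence $E_1\to E\to E_0$, where $E_0$ is $\Lambda_{2k}$ with a curl, and $E_1$ is isotopic to $\Lambda_{2k}^{-1}$. For any matching $b$, the tangles $\Lambda_{2k}^{\pm1}b$ are isotopic to $b$, by swinging the loop of the last strand underneath $b$. So each of $\bar aE_0b$ and $\bar aE_1b$ has free homology in a single degree, with half the rank of that of $\bar aEb$. By exactness both degrees equal $2k$, and $E\to E_0$ is onto in homology.

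Compose with the Reidemeister I equivalence $E_0\to\Lambda_{2k}$, which projects to the resolution of the curl containing a circle and applies $\epsilon$. We get a map $q:E\to\Lambda_{2k}$ which is onto in homology and satisfies
\[
(\epsilon\otimes\id)\pi=tq,
\]
where $t:\Lambda_{2k}\to\id$ is the projection to the $0$-resolution. By Lemma \ref{rigid}, $\Lambda_{2k}\cong A_k[-2k]$, so we can regard $t$ as a class in $\HH^{2k}(A_k)$. Its cone has the required form. The surjection $q:A_k\otimes V\to A_k$ is given by two central elements. They generate the unit ideal of the center, since $A_k$ is finite over its center. So $q$ has a bimodule section, and $t$ is a combination of the two components of $\theta_k$ with central coefficients.
\end{proof}

\subsection{Detecting perfect complexes}

A complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules. We use two standard facts about a natural transformation $u$ of even degree from an exact functor to its shift, commuting with shifts. If $u$ is nilpotent on two terms of an exact triangle, then it is nilpotent on the third. If the functor is the identity, then $u$ is nilpotent on the cone of any power of $u$.

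\begin{lem}\label{perfect}
Let $A''$ be an algebra which is free of finite rank over $R$, and let $N\in D^b(A_k\otimes A'')$ be perfect over $A''$. If the coefficients of $\Theta_k$ act nilpotently on $N$, then $N$ is perfect over $A_k\otimes A''$.
\end{lem}

\begin{proof}
We use induction on $k$; the case $k=0$ is trivial. For a cap $\cap$, the complex $\cap\otimes_{A_k}N$ is an $A''$-summand of $N$, so it is perfect over $A''$. The coefficients of $\Theta_{k-1}$ act nilpotently on it by Proposition \ref{series}(b), so it is perfect over $A_{k-1}\otimes A''$.

Every non-identity crossingless tangle $T$ has the form $T'\cap$, and $T'$ is projective as a left module. Hence $T\otimes_{A_k}N$ is perfect. By Proposition \ref{series}(c), the cone of $t$ on $N$ is perfect, and so is the cone of every power $t^\ell$. For large $\ell$ this power is zero, so a shift of $N$ is a summand of its cone.
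\end{proof}

\section{Cables of the attaching link}

\subsection{The statement}

Let $X$ be a $4$-dimensional handlebody with the integral homology of a point, having one $0$-handle, $n$ $1$-handles, $n$ $2$-handles and no others. Draw it with dotted circles, and let $J=J_1\cup\dots\cup J_n$ be the framed attaching link. We arrange that all strands pass through each dotted circle in the same direction. To do so, add for each generator $y$ a new generator $y'$ and a cancelling $2$-handle with word $yy'$, and slide over it to replace every letter $y^{-1}$ by $y'$. We continue to write $n$ for the number of $1$-handles. Let $r_{ij}$ be the number of times that $J_j$ passes through the $i$th dotted circle. The matrix $(r_{ij})$ is invertible over $\Z$.

Let $J_k(m)\subset S^3$ be obtained by taking $2k$ parallel copies of each $J_j$, following its framing and oriented alternately, and replacing each dotted circle with $m$ positive full twists on the strands through it. Consecutive pairs of strands bound $nk$ disjoint annuli. Pushing these into $S^3\times I$ and removing a disk from each gives a cobordism $G$ from the $nk$-component unlink to $J_k(m)$.

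\begin{prop}\label{functional}
Fix $k\ge1$. For all sufficiently large $m$, there is a chain map $\lambda:\CC(J_k(m))\to R$ of bidegree $(0,2nk)$ such that $\lambda\circ\CC(G)=\epsilon^{\otimes nk}$.
\end{prop}

Thus $\lambda$ behaves like the map induced by a union of disks capping off $J_k(m)$. We prove the proposition in the rest of this section.

\subsection{Cutting the cables}

Present $J$ as the closure of a string link with $n$ strands and the blackboard framing. Then $J_k(m)$ is the closure of a tangle $T$ consisting of $n$ cables. The $i$th twist region of $T$ has $2M_i$ strands, where $M_i=k\sum_jr_{ij}$. Just below it, mark a \emph{box} through which these strands run in parallel. Just below the box, mark a \emph{site} on each cable entering it. Put
\[
A=A_k^{\otimes n},\qquad\Gamma=\bigotimes_iA_{M_i}.
\]

For a bounded above complex $Z$ of finitely generated projective $\Gamma$-bimodules, let $T(Z)$ be the result of inserting $Z$ into the boxes. Let $\BB(Z)$ be the complex of $A$-bimodules obtained by closing the ends of each cable of $T(Z)$ with matchings. Using projective resolutions, we get an exact functor $\BB:D^-(\Gamma^e)\to D^-(A^e)$. Let $\BB_0$ be the complex of $A$-bimodules given by $T$ itself. Write $\Theta^{(j)}$ for $\Theta_k$ on the $j$th factor of $A$.

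\begin{lem}\label{transport}
The augmentation $\BB(\Gamma)\to\BB_0$ is a quasi-isomorphism, and $\BB_0\cong A$. The action of $\Theta_{M_i}$ on $\Gamma$ induces on $\BB(\Gamma)$ the action of
\[
\Xi_i=\prod_j(\Theta^{(j)})^{r_{ij}}.
\]
\end{lem}

\begin{proof}
Insert projectors in any collection of boxes and sites, and close the lower end of each cable with a matching. Now pull the matchings up along their cables, one at a time. A matching passes crossings and twist regions by Reidemeister moves. It passes a projector by Lemma \ref{twist}(a), leaving behind a projector on $2k$ fewer strands. These equivalences commute with the augmentations, and at the end only copies of $P_0=\id$ remain. So deleting the projectors is a quasi-isomorphism. The same retraction without projectors verifies the isotopy hypothesis of Lemma \ref{rigid}. The parity hypothesis holds because cables have an even number of strands and the twists are full. Hence $\BB_0\cong A$.

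Let $P'$ consist of a copy of $P_k$ at every site. Moving it into the boxes, we regard $P'$ as a complex of projective $\Gamma$-bimodules, with an augmentation $P'\to\Gamma$. By the previous paragraph, $\BB(P')\to\BB(\Gamma)$ is an isomorphism. By \eqref{rho} and Proposition \ref{series}(a), $\Theta_{M_i}$ acts on $P'$ as the product of the actions of $\Theta_k$ at the sites of the $i$th box.

Cut $T$ open at all sites. Lemma \ref{rigid} applies to the resulting diagram, and identifies it with a tensor product of copies of $A_k$, one for each segment of cable. Hence $\BB(P')$ is the tensor product, over $j$, of complexes
\[
A_k\otimes_{A_k}P_k\otimes_{A_k}A_k\otimes_{A_k}\cdots\otimes_{A_k}P_k\otimes_{A_k}A_k\cong A_k,
\]
with one $P_k$ for each site on the $j$th cable. A Hochschild class acting on any one of these $P_k$ acts as the same class on the product. The $j$th cable has $r_{ij}$ sites at the $i$th box, which gives the formula.
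\end{proof}

\subsection{Factoring through a perfect bimodule}

The next lemma is where the homological hypothesis on $X$ enters.

\begin{lem}\label{factor}
Let $Z\to\Gamma$ be a morphism from a bounded complex of finitely generated projective $\Gamma$-bimodules. Then $\BB(Z)\to\BB(\Gamma)$ factors through a perfect complex of $A$-bimodules.
\end{lem}

\begin{proof}
List the coefficients of all the $\Theta_{M_i}$ as $u_1,\dots,u_p\in\HH^*(\Gamma)$. They have positive even degrees. Put $Y_0=\Gamma$, and suppose that the given morphism has been lifted to a bounded complex $Y_{\nu-1}$. Since $Z$ is a bounded complex of projectives, $\Hom(Z,Y_{\nu-1}[q])=0$ for large $q$. So the morphism lifts further to the fiber $Y_\nu$ of a high power of $u_\nu$ acting on $Y_{\nu-1}$. In the end we get a factorization $Z\to Y_p\to\Gamma$, where $Y_p$ is built from finitely many shifts of $\Gamma$, and every $u_\nu$ is nilpotent on $Y_p$. We claim that $N=\BB(Y_p)$ is perfect.

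Let $\bar u_\nu\in\HH^*(A)$ be the coefficient of $\Xi_i$ corresponding to $u_\nu$. Both $u_\nu$ and $\bar u_\nu$ give natural transformations of the functor $\BB$, and they commute. Their difference vanishes on $\Gamma$ by Lemma \ref{transport}, so it is nilpotent on $Y_p$. Hence every element of the ideal $I$ generated by the $\bar u_\nu$ acts nilpotently on $N$.

The coefficients of every $\Theta^{(j)}$ lie in $I$. To see this, suppose inductively that all $\Theta^{(j)}$ are congruent to $1$ modulo $I$ and $w^\ell$. The terms in $w^\ell$ of the congruences $\Xi_i\equiv1$ then read
\[
\sum_jr_{ij}\theta_\ell^{(j)}\equiv0\pmod I.
\]
As $(r_{ij})$ is invertible, each $\theta_\ell^{(j)}\equiv0$.

Finally, $N$ is built from finitely many shifts of $A$, so it is bounded, and perfect over $A^{\mathrm{op}}$. Apply Lemma \ref{perfect} to the $n$ left factors $A_k$ in turn, each time letting $A''$ be the tensor product of $A^{\mathrm{op}}$ with the factors already treated. It follows that $N$ is perfect over $A^e$.
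\end{proof}

\subsection{Proof of Proposition \ref{functional}}

Let $Z_i$ be the subcomplex of $P_{M_i}$ in degrees at least $-m$, and put $Z=\bigotimes_iZ_i$. By Lemma \ref{twist}(b), the cone of $Z_i\Omega_{M_i}^m\to\Omega_{M_i}^m$ has height at most a constant minus $m$, and both complexes have height bounded independently of $m$. The rest of the diagram does not depend on $m$. So for large $m$,
\begin{equation}\label{height}
\text{the cone of }T(Z)\to T\text{ has height at most }-2.
\end{equation}
Fix such an $m$, and choose a factorization $\BB(Z)\to N\to A$ as in Lemma \ref{factor}, with $N$ a bounded complex of finitely generated projectives.

Let $(y_\alpha)$ and $(y_\alpha^*)$ be dual $R$-bases of the symmetric algebra $A$. For a finitely generated projective bimodule $N'$, the norm map
\[
N'\otimes_{A^e}A\to\Hom_{A^e}(A,N'),\qquad v\otimes1\mapsto\Big(1\mapsto\sum_\alpha y_\alpha vy_\alpha^*\Big)
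\]
is an isomorphism, and the higher groups $\Ext_{A^e}^i(A,N')$ vanish. Indeed, it suffices to take $N'=A^e\cong\Hom_R(A^e,R)$, where both statements follow by adjunction.

The complex of the closure of $T(Z)$ is the complex $\Hom(\id,T(Z))$ of tangle morphisms. Passing to bimodules, we define $\lambda_Z$ as the composite
\[
\Hom(\id,T(Z))\to\RHom_{A^e}(A,\BB(Z))\to\RHom_{A^e}(A,N)\cong N\otimes_{A^e}A\to A\otimes^L_{A^e}A\xrightarrow{\tr}R.
\]
Its source is a bounded complex of free $R$-modules, so it is represented by a chain map. By \eqref{height}, it extends up to homotopy to a chain map $\lambda:\CC(J_k(m))\to R$.

Let $a$ be the matching which joins consecutive pairs of endpoints, and let $\kappa:\id\to a\bar a$ be the union of $nk$ saddles. The diagram $\bar aTa$ is the $nk$-component unlink, and precomposition with $\kappa$ is the map
\[
\pm\CC(G):\CC(\bar aTa)=\Hom(a\bar a,T)\to\Hom(\id,T)=\CC(J_k(m)).
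\]
Let $v\in H^0(\CC(\bar aTa))$ correspond to $x^{\otimes nk}\in e_aAe_a$ under $\BB_0\cong A$. By \eqref{height}, it lifts to a class $\tilde v\in H^0(e_a\BB(Z)e_a)$.

The saddles $\kappa$ form the upside-down version of the cobordism defining multiplication in $A$. So on bimodules $\kappa$ is the adjoint of multiplication, namely
\[
A\to Ae_a\otimes e_aA,\qquad1\mapsto\sum_\alpha y_\alpha e_a\otimes e_ay_\alpha^*.
\]
Consequently the image of $\tilde v\kappa$ in $\RHom_{A^e}(A,N)$ is the norm of the image of $\tilde v$ in $N$. This gives
\[
\lambda(v\kappa)=\lambda_Z(\tilde v\kappa)=\tr(x^{\otimes nk})=1.
\]

The class $v$ is homogeneous, so we may replace $\lambda$ by its component of quantum degree $2nk$ without changing this value. Then $\lambda\circ\CC(G):V^{\otimes nk}\to R$ has the same degree as $\epsilon^{\otimes nk}$. Since $R$ vanishes in positive quantum degrees, it is an integer multiple of $\epsilon^{\otimes nk}$. It takes the value $\pm1$ on $v$, so the integer is $\pm1$. Changing the sign of $\lambda$ if necessary completes the proof.\qed

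\section{Proofs of Theorems \ref{B} and \ref{C}}

\subsection{Removing the $2$-handles}

Let $X$ be as in the previous section, and let $W_X=(S^3\times I)\natural X$ be the boundary sum along a small ball in $S^3\times\{1\}$. We consider oriented cobordisms $S\subset W_X$ from a link $L\subset S^3\times\{0\}$ to a link $L'\subset S^3\times\{1\}$ which misses that ball. We turn $S$ into a cobordism in the standard cylinder, in three steps.

First, make $S$ transverse to the cocores of the $2$-handles, so that it meets the $2$-handles in parallel copies of their cores. Since $H_2(X)=0$, each component meets each cocore in equally many positive and negative points. Delete the $2$-handles. What remains is a surface in $(S^3\times I)\natural X_1$, where $X_1$ is the union of the $0$- and $1$-handles, with new boundary circles parallel to $J$.

Second, attach cancelling $2$-handles to $X_1$ along meridians of the dotted circles, framed so that cancellation inserts $m$ positive full twists. This embeds $X_1$ in $B^4$, so the surface now lies in $S^3\times I$.

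Third, fix a large integer $d$. Push in annuli spanning new pairs of oppositely oriented parallels of the $J_j$, and tube them to the surface, until every component has exactly $d$ boundary circles of each orientation parallel to each $J_j$. Then move these circles into the standard alternating position.

The result is a cobordism
\[
S(d,m):L\to L'\sqcup J_k(m),\qquad k=d\cdot|\pi_0(S)|,
\]
with Euler characteristic $\chi(S)-2nk$. A \emph{braiding} of $J_k(m)$ is the invertible cobordism traced out by a loop of configurations of the strands of each cable in its cross-sectional disk. Different choices in the third step change $S(d,m)$ only by tube-equivalence and composition with a braiding.

\begin{lem}\label{invariance}
If $S$ and $S'$ are tube-equivalent in $W_X$, then for all large $d$ and all $m$, there is a braiding $\beta$ such that $S(d,m)$ is tube-equivalent to $((L'\times I)\sqcup\beta)\circ S'(d,m)$.
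\end{lem}

\begin{proof}
A tube move can be performed with the cords and the crossing point away from the cocores, and it then gives a tube move on $S(d,m)$. A generic isotopy is transverse to the cocores except at finitely many times, at which a pair of intersection points is created or cancelled; compare \cite{MN}. Between these times the intersection points move within the cocores, and $S(d,m)$ changes by a braiding.

Creating a pair amounts to tubing $S$ to a small unknotted sphere which meets a cocore twice. Outside the $2$-handle, this sphere is an annulus of the kind added in the third step. So the surfaces before and after give the same $S(d,m)$, up to the choices in that step. It suffices to take $d$ larger than all numbers of intersection points which occur.
\end{proof}

\subsection{Proofs of Theorem \ref{B} and Corollary \ref{CorB}}

\begin{proof}[Proof of Theorem \ref{B}]
Let $C\subset W$ be the concordance. Capping the incoming end of $W$ with a ball gives a contractible handlebody $X$ with handles of index at most two and boundary $S^3$. By the disk theorem, $W\cong W_X$, and we can choose the identification of outgoing boundaries to be the identity on a ball containing $L_1$. Both ways of capping one end of $W$ give the same punctured homotopy sphere. So likewise $\bar W\cong W_{X'}$ with $X'\cong-X$. Choose diagrams for $X$ and $X'$ as in the previous section, with attaching links $J$ and $J'$.

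By general position, $\bar C$ misses a vertical tube over the ball along which $X$ is attached. Hence $W\cup\bar W\cong W_{X\natural X'}$, with attaching link $J\sqcup J'$, and we may take
\begin{equation}\label{compose}
(\bar C\circ C)(d,m)=\big(\bar C(d,m)\sqcup(J_k(m)\times I)\big)\circ C(d,m).
\end{equation}

By Proposition \ref{double}, $\bar C\circ C$ is tube-equivalent to a copy of $L_0\times I$ in a neighborhood of a framed arc. The ambient manifold is simply connected, so the arc can be isotoped into the summand $S^3\times I$ and made vertical. Thus $\bar C\circ C$ is tube-equivalent to the trace $S_0\subset S^3\times I$ of an isotopy of $L_0$. Choose $d$ large enough for Lemma \ref{invariance} to apply to this equivalence. This determines $k$. Then choose $m$ large enough for Proposition \ref{functional} to give maps $\lambda$ for $J_k(m)$ and $\lambda'$ for $J'_k(m)$.

By Lemma \ref{invariance}, the cobordism \eqref{compose} is tube-equivalent to $S_0(d,m)$ followed by braidings $\beta$ of $J_k(m)$ and $\beta'$ of $J'_k(m)$. Define
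\[
f=\big(\id\otimes\lambda\,\CC(\beta)^{-1}\big)\circ\CC(C(d,m)),\qquad
g_0=\big(\id\otimes\lambda'\,\CC(\beta')^{-1}\big)\circ\CC(\bar C(d,m)).
\]
Both maps have bidegree $(0,0)$. By \eqref{compose} and Proposition \ref{tube},
\[
g_0f\simeq\pm(\id\otimes\lambda'\otimes\lambda)\circ\CC(S_0(d,m)).
\]

The surface $S_0$ misses the $2$-handles, so all annuli in $S_0(d,m)$ are added in the third step. With suitable choices in that step, $S_0(d,m)$ consists of $S_0$, then saddles which pinch off small unknots, and then the cobordisms $G'$ and $G$ applied to those unknots. By Proposition \ref{functional}, composing with $\lambda'\otimes\lambda$ replaces $G'$ and $G$ with the deaths of the unknots, which cancel the saddles. Therefore $g_0f\simeq\pm\CC(S_0)$. This is a homotopy equivalence, and we let $g$ be $g_0$ followed by its inverse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorB}]
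Tensor $f$ and $g$ with the coefficient ring, letting $H$ act by zero.
\end{proof}

\subsection{The Rasmussen invariant}

We recall two facts from \cite{Ras}; see \cite[Sections 2 and 3]{LS} for the Bar-Natan version of the second. For a knot $K$, the homology of $\CC(K)\otimes\F$ modulo torsion is free over $\F[H]$, with generators in quantum degrees $s^{\F}(K)\pm1$. After inverting $H$, the homology of any link has a basis indexed by its orientations. If every component of a cobordism meets the incoming link, then its map sends the generator of an orientation to a unit multiple of the generator of the induced outgoing orientation, whenever the given orientation extends over the cobordism.

\begin{proof}[Proof of Theorem \ref{C}]
Turning the handle decomposition upside down if necessary, we may assume that $\Sigma$ has no $3$-handles. Then the twice punctured $\Sigma$ is $W_X$ for some $X$ as above. Let $S$ be the given cobordism. For large $d$ and then large $m$, put
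\[
f=(\id\otimes\lambda)\circ\CC(S(d,m)):\CC(K_0)\to\CC(K_1).
\]
This map has bidegree $(0,-2g)$.

Tensor with $\F$ and invert $H$. Let $\xi_+$ and $\xi_-$ be the generators for the alternating orientation of $J_k(m)$ and for its reverse. Up to units, they are images under $\CC(G)$ of generators of the unlink, which are tensor products of copies of $x$ and $H-x$. The map $\epsilon^{\otimes nk}$ takes these to $\pm1$, so $\lambda(\xi_\pm)$ are units. Since $S(d,m)$ is connected, it sends the two generators for $K_0$ to unit multiples of the two generators for $K_1$, tensored with $\xi_+$ and $\xi_-$ respectively. Hence $f$ is an isomorphism on homology after inverting $H$.

The determinant of $f$ on homology modulo torsion is therefore a nonzero homogeneous element of $\F[H]$. Its quantum degree is $2s^{\F}(K_0)-4g-2s^{\F}(K_1)$, which must be at most zero. So $s^{\F}(K_0)-s^{\F}(K_1)\le2g$. The other inequality follows by applying the same argument to $\bar S$, which lies in the twice punctured $-\Sigma$.
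\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
The exterior of a ribbon disk for $K$ has handles of index at most two and the homology of a circle, and its boundary is $S^3_0(K)\cong S^3_0(K')$. As in \cite{MP}, attach a $2$-handle which undoes the surgery on $K'$. Its attaching circle generates the first homology, so the result $X$ is acyclic. It has boundary $S^3$, and $K'$ bounds the cocore of the new handle. Since $X$ has no $3$-handles, $\pi_1(\partial X)\to\pi_1(X)$ is onto, so $X$ is contractible. Thus $X\cup B^4$ is a homotopy sphere without $3$-handles, and $K'$ is concordant to the unknot in the twice punctured $X\cup B^4$. Now apply Theorem \ref{C} with $g=0$.
\end{proof}

\begin{thebibliography}{DLVW}
\bibitem[AR]{AR} I. Agol and Q. Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.
\bibitem[AP]{AP} A. Akhmedov and B. D. Park, \emph{Homotopy four-spheres, projective planes, and circle surgery}, arXiv:2612.08655.
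\bibitem[AB]{AB} L. Avramov and R.-O. Buchweitz, \emph{Support varieties and cohomology over complete intersections}, Invent. Math. 142 (2000).
\bibitem[BN]{BN} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).
\bibitem[BS]{BS} J. Batson and C. Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. 164 (2015).
\bibitem[CGL+]{CGL} C. Caprau, N. Gonz\'alez, C. R. S. Lee, A. Lowrance, R. Sazdanovi\'c and M. Zhang, \emph{On Khovanov homology and related invariants}, arXiv:2002.05247.
\bibitem[DLVW]{DLVW} A. Daemi, T. Lidman, D. S. Vela-Vick and C.-M. M. Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022).
\bibitem[EH]{EH} B. Elias and M. Hogancamp, \emph{Categorical diagonalization of full twists}, arXiv:1801.00191.
\bibitem[FGMW]{FGMW} M. Freedman, R. Gompf, S. Morrison and K. Walker, \emph{Man and machine thinking about the smooth $4$-dimensional Poincar\'e conjecture}, Quantum Topol. 1 (2010).
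\bibitem[Gor]{Gor} C. McA. Gordon, \emph{Ribbon concordance of knots in the $3$-sphere}, Math. Ann. 257 (1981).
\bibitem[GL]{GL} O. S. Gujral and A. S. Levine, \emph{Khovanov homology and cobordisms between split links}, arXiv:2009.03406.
\bibitem[Gut]{Guth} G. Guth, \emph{Ribbon homology cobordisms and link Floer homology}, arXiv:2111.09925.
\bibitem[Kan]{Kang} S. Kang, \emph{Link homology theories and ribbon concordances}, arXiv:1909.06969.
\bibitem[Kho]{Kho} M. Khovanov, \emph{A functor-valued invariant of tangles}, Algebr. Geom. Topol. 2 (2002).
\bibitem[LZ]{LZ} A. S. Levine and I. Zemke, \emph{Khovanov homology and ribbon concordances}, Bull. Lond. Math. Soc. 51 (2019).
\bibitem[LS]{LS} R. Lipshitz and S. Sarkar, \emph{A mixed invariant of nonorientable surfaces in equivariant Khovanov homology}, arXiv:2109.09018.
\bibitem[MMSW]{MMSW} C. Manolescu, M. Marengon, S. Sarkar and M. Willis, \emph{A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds}, Duke Math. J. 172 (2023).
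\bibitem[MN]{MN} C. Manolescu and I. Neithalath, \emph{Skein lasagna modules for $2$-handlebodies}, J. Reine Angew. Math. 788 (2022).
\bibitem[MP]{MP} C. Manolescu and L. Piccirillo, \emph{From zero surgeries to candidates for exotic definite $4$-manifolds}, J. Lond. Math. Soc. 108 (2023).
\bibitem[MZ]{MZ} M. Miller and I. Zemke, \emph{Knot Floer homology and strongly homotopy-ribbon concordances}, arXiv:1903.05772.
\bibitem[MWW]{MWW} S. Morrison, K. Walker and P. Wedrich, \emph{Invariants of $4$-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).
\bibitem[Nak]{Nak} K. Nakamura, \emph{Trace embeddings from zero surgery homeomorphisms}, J. Topol. 16 (2023).
\bibitem[Oga]{Oga} E. Ogasa, \emph{Ribbon-moves of $2$-links preserve the $\mu$-invariant of $2$-links}, J. Knot Theory Ramifications 13 (2004).
\bibitem[Ras]{Ras} J. Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. 182 (2010).
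\bibitem[RW]{RW} Q. Ren and M. Willis, \emph{Khovanov homology and exotic $4$-manifolds}, arXiv:2402.10452.
\bibitem[Roz]{Roz} L. Rozansky, \emph{A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.
\bibitem[Wil]{Wil} M. Willis, \emph{Khovanov homology for links in $\#^r(S^2\times S^1)$}, Michigan Math. J. 70 (2021).
\bibitem[Zem]{Zem} I. Zemke, \emph{Knot Floer homology obstructs ribbon concordance}, Ann. of Math. 190 (2019).
\end{thebibliography}

\end{document}
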